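\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{example}[proposition]{Example}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\scrF}{\mathcal{F}}
\newcommand{\scrD}{\mathcal{D}}
\newcommand{\scrG}{\mathcal{G}}
\newcommand{\bA}{\mathcal{A}}
\newcommand{\OC}{\mathrm{OC}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title[The Fukaya category of the moduli space of bundles]{The Fukaya category of the moduli space of rank two bundles and the open-closed string map}
\author{Claude}
\date{Autonomous unpublished manuscript}


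\begin{abstract}
Let $N_g$ be the moduli space of stable rank two bundles with fixed odd determinant on a curve of genus $g\geq 2$. We prove that $N_g$ satisfies the generation criterion for every $g$ and every eigenvalue $\lambda$ of quantum multiplication by $c_1$. The Fukaya category $\scrF_\lambda(N_g)$ is homologically smooth and proper, and it is split-generated by finitely many images of one explicit Lagrangian under the mapping class group. The open-closed and closed-open string maps are isomorphisms, so Kontsevich's conjecture $QH^*\cong \HH^*(\scrF)$ holds for $N_g$.

The proof is an induction on the genus. It rests on a general criterion which involves no counts of holomorphic curves: given a positive relation among fibred Dehn twists, the vanishing coisotropics resolve the diagonal on each local summand of quantum cohomology on which the monodromy is non-trivial.
\end{abstract}
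\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble}
The Fukaya category of a closed monotone symplectic manifold $X$ consists of pieces $\scrF_\lambda(X)$, indexed by the eigenvalues of quantum multiplication by $c_1(TX)$. Kontsevich \cite{Kontsevich} conjectured that its Hochschild cohomology is the quantum cohomology of $X$. The standard route to this conjecture is Abouzaid's generation criterion \cite{Abouzaid}, in the monotone form due to Ritter--Smith \cite{RS} and Sheridan \cite{Sheridan}: if the open-closed string map
\begin{equation}\label{EqOC}
\OC:\HH_*(\bA)\to QH^*(X)_\lambda
\end{equation}
of a full subcategory $\bA\subset \scrF_\lambda(X)$ hits an invertible element of the generalized eigenspace, then $\bA$ split-generates $\scrF_\lambda(X)$. For general closed manifolds the criterion is developed in \cite{AFOOO}.

The criterion does not provide the Lagrangians, and its hypothesis is hard to check. When $QH^*(X)_\lambda$ is one-dimensional it suffices to show that $\OC\neq 0$, which is how the applications in \cite{RS} are obtained. Beyond that case, the main examples are toric and other Hamiltonian $G$-manifolds \cite{EL}, Fano hypersurfaces \cite{Sheridan}, and intersections of two quadrics \cite{Smith}.

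\subsection{The moduli space of bundles}\label{SubIntroN}
We study the manifolds
\begin{equation}\label{EqN}
N_g=\Big\{(A_1,B_1,\ldots,A_g,B_g)\in SU(2)^{2g}:\ \textstyle\prod_i [A_i,B_i]=-I\Big\}\Big/SU(2).
\end{equation}
They are Fano of complex dimension $3g-3$, they are the phase spaces of instanton Floer theory, and the mapping class group acts on them by symplectomorphisms. By work of Mu\~noz \cite{Munoz1,Munoz2}, $c_1$ has $2g-1$ eigenvalues, of absolute values $8k$ for $0\leq k\leq g-1$. Only the two outermost generalized eigenspaces are one-dimensional; the others contain odd cohomology.

Smith \cite{Smith} determined the Fukaya category of $N_2$, which is an intersection of two quadrics. For general $g$, Belmans--Galkin--Mukhopadhyay \cite{BGM1} constructed monotone tori $T_g\subset N_g$ and computed their disc potentials. To our knowledge, generation was not known for any of the inner eigenvalues when $g\geq 3$.

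Let $T_1=N_1$, which is a point. For $0\leq k\leq g-1$ define
$$
L_{g,k}=\{\,A_{k+2}=\cdots=A_g=-I,\ \ [A_1,B_1,\ldots,A_{k+1},B_{k+1}]\in T_{k+1}\,\}\subset N_g.
$$
This is a monotone Lagrangian, an iterated $S^3$-bundle over a torus of dimension $3k$.

\begin{theorem}\label{ThmMain}
Let $g\geq 2$, and let $\lambda$ be an eigenvalue of $c_1$ on $QH^*(N_g)$, with $|\lambda|=8k$. There is a rank one local system on $L_{g,k}$ with $m_0=\lambda$, and there are finitely many images of this brane under the mapping class group, for which \eqref{EqOC} hits the unit of $QH^*(N_g)_\lambda$. Moreover:
\begin{enumerate}
\item these branes split-generate $\scrF_\lambda(N_g)$;
\item $\scrF_\lambda(N_g)$ is homologically smooth and proper;
\item the string maps are isomorphisms,
$$
\HH_*(\scrF_\lambda(N_g))\xrightarrow{\ \OC\ }QH^*(N_g)_\lambda\xrightarrow{\ \CO\ }\HH^*(\scrF_\lambda(N_g));
$$
\item $HF^*(L_{g,k},L_{g,k})\neq 0$ for this local system, so $L_{g,k}$ is non-displaceable.
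\end{enumerate}
\end{theorem}

\begin{example}
The Lagrangian $L_{g,0}\cong (S^3)^{g-1}$ consists of flat connections which extend over a compression body from genus $g$ to genus one. Every simply connected Lagrangian in $N_g$ has $m_0=0$. So in the Fukaya category, every such Lagrangian is a summand of a twisted complex of compression body Lagrangians.
\end{example}

\subsection{Generation from monodromy}
Let $X$ be closed, simply connected and monotone, with minimal Chern number at least $2$. A \emph{positive relation} in $X$ is a sequence of fibred Dehn twists $\tau_1,\ldots,\tau_m$ such that $\tau_m\circ\cdots\circ\tau_1$ is Hamiltonian isotopic to the identity. Here $\tau_i$ is the twist along a simply connected, spherically fibred coisotropic $C_i\to B_i$; see \ref{SubTriangle}. The fibre product $\widehat C_i=C_i\times_{B_i}C_i$ is a Lagrangian in $X^-\times X$.

The diagonal $\Delta\subset X^-\times X$ has endomorphism algebra $QH^*(X)$. So each idempotent $e\in QH^*(X)$ defines a summand $\Delta_e$.

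\begin{theorem}\label{ThmMonodromy}
Let $\tau_1,\ldots,\tau_m$ be a positive relation in $X$, and let $e\in QH^*(X)$ be a primitive idempotent. Suppose that
$$
(\tau_1^*a-a)*e\neq 0\quad\textrm{for some }a\in H^*(X;\C).
$$
Then $\Delta_e$ is split-generated by the Lagrangians $(\varphi_{i-1}^{-1}\times \mathrm{id})(\widehat C_i)$, for $1\leq i\leq m$, where $\varphi_{i-1}=\tau_{i-1}\circ\cdots\circ\tau_1$.
\end{theorem}

The use of positive relations to prove split-generation is due to Seidel \cite[Sec.~5]{Seidel}. The exact triangles of the twists compose to an endomorphism $s$, and one needs to know that $s$ is nilpotent. Seidel obtains this from gradings. In the monotone setting, Smith \cite{Smith} obtains it by identifying $s$ with a count of holomorphic sections, which he computes for pencils of quadrics.

We do not compute $s$. In a local algebra, $s$ is either nilpotent or invertible. We show that invertibility would force $\tau_1$ to act trivially on that algebra.

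\subsection{Outline of the proof}
A Dehn twist about a non-separating curve acts on $N_g$ as a fibred twist along an $S^3$-bundle over $N_{g-1}$, and the chain relation gives a positive relation. Theorem \ref{ThmMonodromy} applies to all the inner eigenvalues, since the twist acts non-trivially on their odd cohomology.

The fibre product $\widehat C$ is the pull-back of the diagonal of $N_{g-1}$. So if that diagonal is split-generated by product Lagrangians, the same holds for the inner summands of the diagonal of $N_g$. The two outer summands are fields, and the torus $T_g$ takes care of them. This closes the induction. We then pass from the resolution of the diagonal to the string maps, following Abouzaid--Smith \cite{AS}, Ganatra \cite{Ganatra} and Sanda \cite{Sanda}.

\subsection{Remarks}\strut

\noindent\textbf{Remark about foundations.} We construct no new moduli spaces. The results from monotone and quilted Floer theory that we use are stated in Section \ref{SecFloer}. The results about $N_g$ that we quote are in Section \ref{SecModuli}.

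\noindent\textbf{Remark about scope.} One expects the summands $\scrF_\lambda(N_g)$ to be Fukaya categories of symmetric products of the curve; compare \cite{Smith,BGM2}. We do not prove this. Theorem \ref{ThmMain} reduces it to a question about the finite-dimensional $A_\infty$-algebra of our generators.

\section{The monotone Fukaya category}\label{SecFloer}

\subsection{Conventions}
All symplectic manifolds are closed and simply connected, with $[\omega]=c_1$, and $c_1$ takes no value $\pm1$ on spheres. A point is allowed. We work over $\C$ with $\Z/2$-gradings, and set the Novikov variable to $1$.

Each manifold $X$ carries a background class $b\in H^2(X;\Z/2)$. It weights the Gromov--Witten invariants of a class $A$ by $(-1)^{b(A)}$. Our main interest is in $b=0$, but the induction requires the other classes too. We give $X^-=(X,-\omega)$ the background class $b+w_2(X)$.

A \emph{brane} is a closed, connected, oriented, monotone Lagrangian with a relative spin structure and a rank one $\C^*$-local system. The weighted count of Maslov index two discs through a point of $L$ is $m_0(L)\in\C$. It vanishes if $L$ is simply connected, as the minimal Maslov number is then at least $4$. The branes with $m_0=\lambda$ are the objects of $\scrF_\lambda(X)$. We abbreviate
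$$
\scrD(X)=D^\pi\scrF_0(X^-\times X),
$$
where $D^\pi$ is the split-closed derived category. It contains the graph $\gr(\varphi)=\{(x,\varphi(x))\}$ of each symplectomorphism preserving $b$. It also contains the products $L\times L'$ of branes with $m_0(L)=m_0(L')$. We write $\langle \mathcal S\rangle$ for the split-closed triangulated subcategory generated by a set of objects $\mathcal S$.

Let $e_\lambda$ be the unit of $QH^*(X)_\lambda$. If $e$ is a primitive idempotent, then $QH^*(X)e$ is a finite-dimensional graded-commutative local algebra. So each of its elements is nilpotent or invertible.

\subsection{The string maps}\label{SubString}
The following are proved in \cite[Sections 8, 9, 11]{RS} and \cite[Section 2]{Sheridan}. Here $\bA\subset\scrF_\lambda(M)$ is a full subcategory.
\begin{enumerate}
\item[(S1)] Through $\CO$, the algebra $QH^*(M)$ acts on $D^\pi\scrF_\lambda(M)$ by graded natural transformations of the identity, equivariantly for symplectomorphisms. The idempotent $e_\mu$ acts as the identity if $\mu=\lambda$, and as zero otherwise.
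\item[(S2)] $\OC:\HH_*(\bA)\to QH^*(M)_\lambda$ is a map of $QH^*(M)$-modules. The map $\CO$ is its transpose under Poincar\'e duality. The same holds for the length zero parts $\OC^0,\CO^0$, so $\OC^0$ is non-zero on $HF^*(L,L)$ whenever this group is non-zero.
\item[(S3)] (Cardy relation, length zero.) For $x\in HF^*(L,L)$, the endomorphism $\CO^0(\OC^0(x))$ of any brane $K\in\scrF_\lambda(M)$ is a finite sum of composites $K\to L\to K$.
\item[(S4)] If $\OC|_{\bA}$ hits an invertible element of $QH^*(M)_\lambda$, then $\bA$ split-generates $\scrF_\lambda(M)$.
\end{enumerate}
We also use the following result \cite{Ganatra,Sanda}. It combines the compatibility of $\OC$ with the Mukai pairing and Shklyarov's non-degeneracy theorem \cite{Shklyarov}.
\begin{enumerate}
\item[(S5)] If $\bA$ is homologically smooth, then $\OC|_\bA$ is injective and the Poincar\'e pairing is non-degenerate on its image.
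\end{enumerate}

\subsection{The action on correspondences}\label{SubAction}
By (S1), the algebra $QH^*(X)\otimes QH^*(X)$ acts on $\scrD(X)$. On a product brane, the two tensor factors act through the two factors of the K\"unneth decomposition. On the diagonal we have the PSS isomorphism $\mathrm{End}^*(\Delta)\cong QH^*(X)$, and $a\otimes a'$ acts as $a*a'$. Applying $\mathrm{id}\times\varphi$ to $\Delta$ gives
\begin{equation}\label{EqGraph}
1\otimes a=\varphi^*a\otimes 1\quad\textrm{as endomorphisms of }\gr(\varphi).
\end{equation}

For an idempotent $e\in QH^*(X)$ and $P\in\scrD(X)$, let $P_e$ be the summand of $P$ cut out by $e\otimes 1$. By naturality, $P\mapsto P_e$ is an exact functor. The map $\mathrm{id}\times\varphi$ commutes with the action of the first tensor factor, so
\begin{equation}\label{EqEnd}
\mathrm{End}^*(\gr(\varphi)_e)\cong \mathrm{End}^*(\Delta_e)\cong QH^*(X)e.
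\end{equation}
By (S1) for $X$,
\begin{equation}\label{EqProductSplit}
(L\times L')_{e_\lambda}=L\times L'\ \textrm{ if } m_0(L)=\lambda,\qquad (L\times L')_{e_\lambda}=0\ \textrm{ otherwise}.
\end{equation}

\subsection{Functors from correspondences}
We use two consequences of the $A_\infty$-functors of Ma'u--Wehrheim--Woodward \cite{MWW} and the geometric composition theorem \cite{WW1}. They are also used with branes of Maslov number two in \cite{Smith,EL}. Rank one local systems enter only as weights on the curve counts.
\begin{enumerate}
\item[(Q1)] A simply connected brane $\Gamma\subset M_0^-\times M_1$ defines an $A_\infty$-functor from $\scrF_\lambda(M_0)$ to the extended Fukaya category $\scrF^\#_\lambda(M_1)$, which contains $\scrF_\lambda(M_1)$ as a full subcategory. If the geometric composition of $L$ with $\Gamma$ is embedded, then it is a brane with the same value of $m_0$, isomorphic to the image of $L$.
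\item[(Q2)] For a full subcategory $\bA\subset\scrF_\lambda(X)$, there is an exact functor $\mathfrak B$ from $\scrD(X)$ to the derived category of $\bA$-bimodules, with
$$
H^*\big(\mathfrak B(P)(K,K')\big)\cong \mathrm{Hom}^*(K\times K',P).
$$
It sends $\Delta$ to the diagonal bimodule. For $L,L'\in\bA$, it sends $L\times L'$ to the tensor product of the two Yoneda modules. See \cite[Section 7]{AS} and \cite[Section 3]{Smith}.
\end{enumerate}

\subsection{The exact triangle}\label{SubTriangle}
A coisotropic $C\subset X$ is \emph{spherically fibred} if its null foliation is a bundle $\pi:C\to B$ with fibre $S^c$ and structure group $SO(c+1)$. We assume that $c\geq 2$, that $C$ is simply connected, and that it is a brane in $B^-\times X$. The fibred Dehn twist $\tau_C$ is the model twist of $T^*S^c$, performed in each fibre of a neighbourhood of $C$. Wehrheim--Woodward \cite{WW2} prove the following; see also \cite{MakWu}.
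\begin{enumerate}
\item[(Q3)] For a simply connected brane $L\subset X$, there is a morphism from $L$ to a shift of $\tau_C(L)$. Its cone is a shift of the generalized Lagrangian obtained by composing $L$ first with $C^t$ and then with $C$.
\end{enumerate}

\begin{lemma}\label{LemTriangle}
For each symplectomorphism $\varphi$ of $X$ preserving $b$, there is a morphism in $\scrD(X)$ from $\gr(\varphi)$ to a shift of $\gr(\tau_C\circ\varphi)$ whose cone is a shift of $(\varphi^{-1}\times\mathrm{id})(\widehat C)$.
\end{lemma}
\begin{proof}
Apply (Q3) in $X^-\times X$ to the brane $\gr(\varphi)$ and the coisotropic $X\times C\to X\times B$, whose twist is $\mathrm{id}\times\tau_C$.

The graph is transverse to $X\times C$. Its first composition is the embedded Lagrangian $\{(x,\pi(\varphi(x))):\varphi(x)\in C\}\subset X^-\times B$. The second composition is the preimage of this under the submersion $\mathrm{id}\times\pi$, namely
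$$
\{(x,y)\in\varphi^{-1}(C)\times C:\ \pi(\varphi(x))=\pi(y)\}=(\varphi^{-1}\times\mathrm{id})(\widehat C).
$$
Both compositions are embedded, so the claim follows from (Q1).
\end{proof}

\section{Resolutions of the diagonal}\label{SecDiagonal}

\subsection{One-dimensional summands}

\begin{lemma}\label{LemField}
Suppose that $QH^*(X)_\lambda$ is one-dimensional, and that $L$ is a brane with $m_0(L)=\lambda$ and $HF^*(L,L)\neq 0$. Then $\Delta_{e_\lambda}\in\langle L\times L\rangle$.
\end{lemma}
\begin{proof}
Write $e=e_\lambda$. The brane $L\times L$ has non-zero Floer cohomology, on which $e\otimes e$ acts as the identity. By (S2), its image under $\OC^0$ is a non-zero subspace of
$$
(e\otimes e)\,QH^*(X^-\times X)=\C\cdot(e\otimes e).
$$
Hence $e\otimes e=\OC^0(x)$ for some $x$. By (S3), the idempotent $\CO^0(e\otimes e)=e\in\mathrm{End}^*(\Delta)$ factors through a finite direct sum of shifts of $L\times L$. So $\Delta_e$ is a summand of that sum.
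\end{proof}

\subsection{Pulling back a resolution}

\begin{lemma}\label{LemPullback}
Let $\pi:C\to B$ be a spherically fibred coisotropic in $X$, as in \ref{SubTriangle}. If $\Delta_B\in\langle L_j\times L_j'\rangle_j$ in $\scrD(B)$, then
$$
\widehat C\in\big\langle \pi^{-1}(L_j)\times\pi^{-1}(L_j')\big\rangle_j\quad\textrm{in }\scrD(X),
$$
and $m_0(\pi^{-1}(L_j))=m_0(L_j)$.
\end{lemma}
\begin{proof}
View $C\times C$ as a simply connected correspondence from $B^-\times B$ to $X^-\times X$. Its composition with any Lagrangian $P$ is embedded and equals $(\pi\times\pi)^{-1}(P)$, because $\pi$ is a submersion and $C\to X$ is an embedding.

So the functor of (Q1) sends $\Delta_B$ to $\widehat C$, and $L_j\times L_j'$ to $\pi^{-1}(L_j)\times\pi^{-1}(L_j')$. An $A_\infty$-functor preserves cones and summands, so the asserted relation holds in the extended category. All the objects in it lie in the full subcategory $\scrF_0(X^-\times X)$, so it holds in $\scrD(X)$. The equality of $m_0$-values is (Q1) for $C$ itself.
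\end{proof}

\subsection{From the diagonal to the string maps}

\begin{proposition}\label{PropResolution}
Suppose that $QH^*(X)_\lambda$ is a non-zero local algebra, and that $\Delta_{e_\lambda}$ is split-generated by products of branes from a finite set $\scrG$. Let $\bA\subset\scrF_\lambda(X)$ be the full subcategory of those branes in $\scrG$ with $m_0=\lambda$.

Then $\bA$ is non-zero and homologically smooth, and $\OC:\HH_*(\bA)\to QH^*(X)_\lambda$ is an isomorphism. Moreover $\bA$ split-generates $\scrF_\lambda(X)$, and both string maps of $\scrF_\lambda(X)$ are isomorphisms with $QH^*(X)_\lambda$.
\end{proposition}
\begin{proof}
Apply the exact functor $P\mapsto P_{e_\lambda}$. By \eqref{EqProductSplit},
$$
\Delta_{e_\lambda}\in\langle L\times L':\ L,L'\in\bA\rangle.
$$
Since $\Delta_{e_\lambda}\neq 0$, some object of $\bA$ is non-zero.

For $\mu\neq\lambda$ and $K,K'\in\bA$, the idempotent $e_\lambda\otimes 1$ acts as the identity on $K\times K'$ and as zero on $\Delta_{e_\mu}$. So there are no non-zero morphisms between these objects, and $\mathfrak B(\Delta_{e_\mu})=0$ by (Q2). Hence $\mathfrak B(\Delta_{e_\lambda})\cong\mathfrak B(\Delta)$ is the diagonal bimodule. It is therefore split-generated by tensor products of Yoneda modules, which says that $\bA$ is smooth.

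Let $I\subset QH^*(X)_\lambda$ be the image of $\OC|_\bA$. By (S2), it is a non-zero ideal. Suppose that $I$ is proper. Then it is nilpotent, and a non-zero element $x$ of its last non-zero power satisfies $x*I=0$. So
$$
\langle x,y\rangle=\langle x*y,1\rangle=0\quad\textrm{for all }y\in I,
$$
which contradicts (S5). Thus $\OC|_\bA$ is surjective, and by (S5) it is injective.

By (S4), $\bA$ split-generates $\scrF_\lambda(X)$. By Morita invariance, $\OC$ is an isomorphism for the whole category. So is its transpose $\CO$.
\end{proof}

\section{The monodromy criterion}\label{SecMonodromy}

\subsection{Proof of Theorem \ref{ThmMonodromy}}
We suppress shifts from the notation. Let $\varphi_0=\mathrm{id}$ and $\varphi_i=\tau_i\circ\varphi_{i-1}$, and put
$$
R_i=(\varphi_{i-1}^{-1}\times\mathrm{id})(\widehat C_i),\qquad \mathcal R=\langle R_1,\ldots,R_m\rangle.
$$
Lemma \ref{LemTriangle} gives morphisms $f_i:\gr(\varphi_{i-1})\to\gr(\varphi_i)$ with cones $R_i$. Since $\varphi_m$ is Hamiltonian isotopic to the identity, $\gr(\varphi_m)\cong\Delta$. Passing to $e$-summands, we obtain
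$$
\Delta_e\xrightarrow{\,f_1\,}\gr(\varphi_1)_e\xrightarrow{\,f_2\,}\cdots\xrightarrow{\,f_m\,}\gr(\varphi_m)_e\cong\Delta_e.
$$
Call the composite $s$. It is a homogeneous element of the local algebra $QH^*(X)e$. The cone of each arrow is a summand of some $R_i$. By the octahedral axiom,
\begin{equation}\label{EqCones}
\mathrm{Cone}(s^n)\in\mathcal R\quad\textrm{for all }n\geq 1.
\end{equation}

\emph{Claim: $s$ is not invertible.} Suppose that it is. Then $f_1$ has the left inverse $h=s^{-1}f_m\cdots f_2$, and $f_1h$ is a non-zero idempotent endomorphism of $\gr(\tau_1)_e$. By \eqref{EqEnd}, the endomorphism algebra of that object is local. So $f_1h$ is the identity, and $f_1$ is an isomorphism.

For any $a\in QH^*(X)$, consider the class
$$
u=1\otimes a-\tau_1^*a\otimes 1\in QH^*(X^-\times X).
$$
By \eqref{EqGraph}, it acts as zero on $\gr(\tau_1)_e$. The action is natural, so $u$ also acts as zero on the isomorphic object $\Delta_e$. On $\Delta_e$, however, it acts as $(a-\tau_1^*a)*e$. This vanishes for all $a$ only if the hypothesis fails, which proves the Claim.

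It follows that $s^n=0$ for some $n$. Then $\mathrm{Cone}(s^n)$ is the direct sum of two shifts of $\Delta_e$, and \eqref{EqCones} gives $\Delta_e\in\mathcal R$.\qed

\subsection{Lefschetz pencils}
Before turning to $N_g$, we record the case in which the bases $B_i$ are points.

\begin{corollary}
Let $X$ be a Fano manifold of complex dimension $n\geq 3$ and index at least $2$, which is a smooth member of a Lefschetz pencil. Let $V$ be a vanishing cycle, with Poincar\'e dual class $v$. If $QH^*(X)_0$ is local and $v*e_0\neq 0$, then finitely many monodromy images of vanishing cycles split-generate $\scrF_0(X)$, and both string maps are isomorphisms in eigenvalue $0$.
\end{corollary}
\begin{proof}
Blow up the base locus. The relative anticanonical class defines a monotone symplectic form on the fibres. The monodromy is a positive relation among Dehn twists in spheres $V_1=V,V_2,\ldots,V_m$, and here $\widehat C_i=V_i\times V_i$. The Picard--Lefschetz formula reads $\tau_1^*a-a=\pm\langle a,V\rangle\,v$. Since $v\neq 0$, we can choose $a$ with $\langle a,V\rangle\neq 0$. Now apply Theorem \ref{ThmMonodromy} and Proposition \ref{PropResolution}.
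\end{proof}

\section{The moduli space of bundles}\label{SecModuli}

\subsection{Topology}\label{SubTopology}
The following facts are classical \cite{AB,Newstead}. For $g\geq 2$, the manifold $N_g$ is closed and simply connected, with $H^2(N_g;\Z)=\Z\alpha$ and $c_1=2\alpha$. The Atiyah--Bott form represents a positive multiple of $\alpha$, with a factor independent of $g$. So $N_g$ satisfies our conventions, and it has two background classes, $b=0$ and $b=\alpha \bmod 2$.

Let $\Mod_g$ be the mapping class group of a genus $g$ surface with one boundary circle. It acts on the free group with generators $a_1,b_1,\ldots,a_g,b_g$, fixing the word $\prod[a_i,b_i]$. Hence it acts on \eqref{EqN}, by symplectomorphisms. It fixes $\alpha$, and it acts on $H^3(N_g;\C)\cong\C^{2g}$ through the standard irreducible representation of $Sp(2g,\Z)$.

\subsection{The positive relation}\label{SubRelation}
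Consider
$$
C=\{A_g=-I\}\subset N_g,\qquad \pi:C\to N_{g-1},
$$
where $\pi$ forgets $A_g$ and $B_g$. The map is well-defined because $[-I,B_g]=I$. Its fibre is the three-sphere of values of $B_g$, and its structure group is $SO(3)$ acting by conjugation. The submanifold $C$ is a spherically fibred coisotropic with reduction $N_{g-1}$ \cite{WW2}.

Since the fibre is $2$-connected, $C$ is simply connected and $\pi^*$ is an isomorphism on $H^2(\,\cdot\,;\Z/2)$. So for each background class on $N_g$ there is a background class on $N_{g-1}$ for which $C$ is a brane.

The Dehn twist $t$ about the curve $a_g$ acts by $B_g\mapsto B_gA_g^{\pm1}$. Write $\mathrm{tr}\,A_g=2\cos\theta$ with $\theta\in[0,\pi]$. Away from $C=\{\theta=\pi\}$, the map $t$ is the time one Hamiltonian flow of a multiple of $\theta^2$ \cite{Goldman}. This identifies it with a fibred twist: $t$ is Hamiltonian isotopic to $\tau_C^{\epsilon}$, where the sign $\epsilon$ depends only on orientation conventions. See \cite{WW2} and \cite{Smith}, where the observation is credited to Callahan and Seidel. We orient the surface so that $\epsilon=1$.

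\begin{lemma}\label{LemRelation}
There is a positive relation in $N_g$ whose coisotropics are $\chi_i(C)$, for some $\chi_i\in\Mod_g$. Each twist $\tau_i$ is Hamiltonian isotopic to the action of $\chi_it\chi_i^{-1}$, and we may take $\chi_1=1$.
\end{lemma}
\begin{proof}
Let $t_1,\ldots,t_{2g}$ be the Dehn twists about a chain of $2g$ non-separating curves. The chain relation \cite[Section 4.4]{FM} says that $(t_1\cdots t_{2g})^{4g+2}$ is the twist about the boundary. The boundary twist acts on the free group by conjugation with $\prod[a_i,b_i]$ or its inverse. That word has the central holonomy $-I$, so the boundary twist acts trivially on $N_g$.

Each $t_j$ is conjugate to $t$ in $\Mod_g$. Conjugating the whole relation, we may assume that the first twist applied is $t$.
\end{proof}

\subsection{Quantum cohomology}
We need the following part of Mu\~noz's computation.

\begin{theorem}[Mu\~noz \cite{Munoz1,Munoz2}]\label{ThmMunoz}
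Let $g\geq 2$ and $b=0$. The eigenvalues of $c_1$ on $QH^*(N_g)$ are the distinct numbers
$$
\lambda_r=8r\,i^{\,g-1-|r|},\qquad -(g-1)\leq r\leq g-1.
$$
Each generalized eigenspace is a local algebra. It is one-dimensional if $|r|=g-1$. If $|r|\leq g-2$, then $H^3(N_g)*e_{\lambda_r}\neq 0$.
\end{theorem}

In Mu\~noz's notation, $QH^*(N_g)=\bigoplus_j\Lambda^j_0H^3\otimes F_{g-j}$. The ring $F_h$ is a product of local rings indexed by $|r|\leq h-1$, of which the two outermost are one-dimensional. The last assertion of the Theorem comes from the summand $j=1$.

The same statement holds for the non-zero background class, with eigenvalues $i\lambda_r$. Indeed, a curve $A$ with $\alpha(A)=d$ lowers the degree of a quantum product by $4d$. So multiplication by $e^{\pi i j/4}$ on $H^j$ is a $\Mod_g$-equivariant isomorphism from the twisted ring to the untwisted one, and it multiplies $c_1$ by $i$.

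For either background class, we call the two eigenvalues of absolute value $8(g-1)$ \emph{outer}, and the others \emph{inner}.

\begin{lemma}\label{LemInner}
If $\lambda$ is inner, then $(t^*a-a)*e_\lambda\neq 0$ for some $a\in H^3(N_g;\C)$.
\end{lemma}
\begin{proof}
The idempotent $e_\lambda$ is a polynomial in $c_1$, so it is $\Mod_g$-invariant. Hence $a\mapsto a*e_\lambda$ is an equivariant map defined on the irreducible representation $H^3$. It is non-zero by Theorem \ref{ThmMunoz}, so it is injective. Finally, $t$ acts on $H^3$ as a non-trivial transvection.
\end{proof}

\subsection{The outer eigenvalues}

\begin{theorem}[Belmans--Galkin--Mukhopadhyay \cite{BGM1}]\label{ThmBGM}
For $g\geq 2$ there is a monotone Lagrangian torus $T_g\subset N_g$ whose disc potential $W$ is the graph potential of a trivalent graph of genus $g$.
\end{theorem}

A graph potential is a sum over the $2g-2$ vertices of the graph. Each vertex contributes
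$$
xyz+\frac{x}{yz}+\frac{y}{xz}+\frac{z}{xy},
$$
or the same expression with the variables inverted, where $x,y,z$ are the variables of the incident edges. The four exponents sum to zero. So the trivial local system is a critical point of $W$, with critical value $8(g-1)$.

\begin{lemma}\label{LemOuter}
For either background class and each outer eigenvalue $\lambda$, there is a brane on $T_g$ with $m_0=\lambda$ and non-zero Floer cohomology.
\end{lemma}
\begin{proof}
Write $\lambda=8(g-1)\zeta$. Then $\zeta^2=1$ if $b=0$, and $\zeta^2=-1$ otherwise. In both cases $\zeta^{c_1(A)}=(-1)^{b(A)}$ for all $A\in H_2(N_g)$.

The class $2\alpha=c_1$ vanishes on $T_g$, whose cohomology is torsion-free. So $b|_{T_g}=0$, and $T_g$ has a relative spin structure. Changing from the spin structure to this one multiplies the count of discs in a class $\beta$ by $\varepsilon(\beta)$. Here $\varepsilon:H_2(N_g,T_g)\to\{\pm1\}$ is a character which restricts to $(-1)^b$ on $H_2(N_g)$; see \cite[Section 8.1]{FOOO}.

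Let $\mu$ be the Maslov index. The character $\beta\mapsto\varepsilon(\beta)\,\zeta^{\mu(\beta)/2}$ is trivial on $H_2(N_g)$. Since $H_1(N_g)=0$, it descends to a character $\rho$ of $H_1(T_g)$. The twisted potential $W_b$ then satisfies
$$
W_b(\rho z)=\zeta\,W(z).
$$
So $\rho$ is a critical point of $W_b$ with critical value $\lambda$. A monotone torus has non-zero Floer cohomology at each critical point of its potential \cite{BC}.
\end{proof}

\section{Generation}\label{SecGeneration}

\subsection{The branes}
Fix a background class on $N_g$. By \ref{SubRelation}, it determines background classes on $N_{g-1},\ldots,N_1$. We define a finite set of \emph{standard branes} in $N_g$ by induction.

For $g=1$ there is one standard brane, the point. For $g\geq 2$, the standard branes are the two branes on $T_g=L_{g,g-1}$ given by Lemma \ref{LemOuter}, together with the preimages $\pi^{-1}(L)$ of the standard branes $L$ in $N_{g-1}$.

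Since $\pi^{-1}(L_{g-1,k})=L_{g,k}$ and $m_0$ is preserved, there is one standard brane on $L_{g,0}$, with $m_0=0$. For each $1\leq k\leq g-1$ there are two standard branes on $L_{g,k}$, with opposite $m_0$-values of absolute value $8k$. In particular, distinct standard branes have distinct $m_0$-values.

\subsection{The induction}

\begin{theorem}\label{ThmDiagonal}
For every $g\geq 1$ and every background class, the diagonal of $N_g$ is split-generated by finitely many products $\chi(L)\times\chi'(L)$, where $L$ is a standard brane and $\chi,\chi'\in\Mod_g$.
\end{theorem}
\begin{proof}
For $g=1$ the diagonal is the product of two points. Let $g\geq 2$, and assume the statement for $g-1$ and all background classes. Let $\mathcal P\subset\scrD(N_g)$ be split-generated by all the products in the statement. It is preserved by $\Mod_g\times\Mod_g$. Any one object of $\mathcal P$ is split-generated by finitely many products. Since $\Delta=\bigoplus_\lambda\Delta_{e_\lambda}$, it suffices to show that each $\Delta_{e_\lambda}$ lies in $\mathcal P$.

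\emph{Step 1: the outer eigenvalues.} These have one-dimensional generalized eigenspaces. So $\Delta_{e_\lambda}\in\mathcal P$ by Lemmas \ref{LemOuter} and \ref{LemField}.

\emph{Step 2: $\widehat C\in\mathcal P$.} By the inductive hypothesis and Lemma \ref{LemPullback}, $\widehat C$ is split-generated by products
$$
\pi^{-1}(\chi(L))\times\pi^{-1}(\chi'(L)),\qquad \chi,\chi'\in\Mod_{g-1},
$$
where $L$ is a standard brane in $N_{g-1}$. Extend $\chi$ to $\widetilde\chi\in\Mod_g$ by letting it fix $a_g$ and $b_g$. Then $\widetilde\chi$ preserves $C$, and $\pi\circ\widetilde\chi=\chi\circ\pi$. So $\pi^{-1}(\chi(L))=\widetilde\chi(\pi^{-1}(L))$, and similarly for $\chi'$. Hence these products lie in $\mathcal P$.

\emph{Step 3: the inner eigenvalues.} By Theorem \ref{ThmMunoz}, the idempotent $e_\lambda$ is primitive. By Lemma \ref{LemInner}, the positive relation of Lemma \ref{LemRelation} satisfies the hypothesis of Theorem \ref{ThmMonodromy}. So $\Delta_{e_\lambda}$ is split-generated by the Lagrangians
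$$
\big(\varphi_{i-1}^{-1}\chi_i\times\chi_i\big)(\widehat C),\qquad 1\leq i\leq m.
$$
Each $\varphi_{i-1}$ is Hamiltonian isotopic to the action of a mapping class. By Step 2, all these Lagrangians lie in $\mathcal P$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}
Let $\scrG$ be the finite set of branes which occur as factors in Theorem \ref{ThmDiagonal}. By Theorem \ref{ThmMunoz}, each $QH^*(N_g)_\lambda$ is local. So Proposition \ref{PropResolution} applies to every eigenvalue $\lambda$.

The resulting subcategory $\bA$ is non-zero, and its objects are images of standard branes with $m_0=\lambda$. There is only one such standard brane, and it is supported on $L_{g,k}$ with $8k=|\lambda|$. Its Floer cohomology is non-zero, since that of one of its images is. This proves (4).

The Proposition also shows that $\OC|_\bA$ hits the unit, and it gives (1) and (3). The category $\scrF_\lambda(N_g)$ is proper because its objects are closed Lagrangians. It is smooth because it is Morita equivalent to $\bA$. This proves (2).\qed

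\medskip
\noindent\textbf{Remark.} \emph{The proof gives the same conclusions for the non-zero background class. Both classes occur in the induction, which accounts for the factors of $i$ in Theorem \ref{ThmMunoz}.}

\begin{thebibliography}{99}

\bibitem{Abouzaid} M.~Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).

\bibitem{AFOOO} M.~Abouzaid, K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

\bibitem{AS} M.~Abouzaid, I.~Smith, \emph{Homological mirror symmetry for the $4$-torus}, Duke Math. J. 152 (2010).

\bibitem{AB} M.~F.~Atiyah, R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem{BGM1} P.~Belmans, S.~Galkin, S.~Mukhopadhyay, \emph{Graph potentials and symplectic geometry of moduli spaces of vector bundles}, arXiv preprint (2022).

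\bibitem{BGM2} P.~Belmans, S.~Galkin, S.~Mukhopadhyay, \emph{Decompositions of moduli spaces of vector bundles and graph potentials}, Forum Math. Sigma 11 (2023).

\bibitem{BC} P.~Biran, O.~Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. 16 (2012).

\bibitem{EL} J.~D.~Evans, Y.~Lekili, \emph{Generating the Fukaya categories of Hamiltonian $G$-manifolds}, J. Amer. Math. Soc. 32 (2019).

\bibitem{FM} B.~Farb, D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem{Ganatra} S.~Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem{Goldman} W.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

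\bibitem{Kontsevich} M.~Kontsevich, \emph{Homological algebra of mirror symmetry}, Proc. ICM (Z\"urich, 1994).

\bibitem{MakWu} C.~Y.~Mak, W.~Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. 154 (2018).

\bibitem{MWW} S.~Ma'u, K.~Wehrheim, C.~Woodward, \emph{$A_\infty$ functors for Lagrangian correspondences}, Selecta Math. 24 (2018).

\bibitem{Munoz1} V.~Mu\~noz, \emph{Ring structure of the Floer cohomology of $\Sigma\times S^1$}, Topology 38 (1999).

\bibitem{Munoz2} V.~Mu\~noz, \emph{Quantum cohomology of the moduli space of stable bundles over a Riemann surface}, Duke Math. J. 98 (1999).

\bibitem{Newstead} P.~E.~Newstead, \emph{Characteristic classes of stable bundles of rank $2$ over an algebraic curve}, Trans. Amer. Math. Soc. 169 (1972).

\bibitem{RS} A.~F.~Ritter, I.~Smith, \emph{The monotone wrapped Fukaya category and the open-closed string map}, Selecta Math. 23 (2017).

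\bibitem{Sanda} F.~Sanda, \emph{Computation of quantum cohomology from Fukaya categories}, Int. Math. Res. Not. (2021).

\bibitem{Seidel} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.

\bibitem{Sheridan} N.~Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).

\bibitem{Shklyarov} D.~Shklyarov, \emph{Hirzebruch--Riemann--Roch-type formula for DG algebras}, Proc. Lond. Math. Soc. 106 (2013).

\bibitem{Smith} I.~Smith, \emph{Floer cohomology and pencils of quadrics}, Invent. Math. 189 (2012).

\bibitem{WW1} K.~Wehrheim, C.~Woodward, \emph{Floer cohomology and geometric composition of Lagrangian correspondences}, Adv. Math. 230 (2012).

\bibitem{WW2} K.~Wehrheim, C.~Woodward, \emph{Exact triangle for fibered Dehn twists}, Res. Math. Sci. 3 (2016).

\end{thebibliography}
\end{document}
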